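\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\textnormal{SL}}
\newcommand{\GL}{\textnormal{GL}}
\newcommand{\KL}{\textnormal{KL}}

\title[Weak compactness and relative Property T for smooth actions]{A characterization of weak compactness for smooth actions, and relative Property~T on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a countable group $\Gamma$ act smoothly on a manifold $X$, preserving a finite volume. We prove that the action is weakly compact in the sense of Ozawa and Popa if and only if the volume lifts to an invariant measure on the flag bundle of $X$. Hence $L^\infty(X)\rtimes\Gamma$ is weakly amenable exactly when $\Gamma$ is weakly amenable and such a lift exists. On surfaces we obtain a dichotomy, which holds for all subrelations as well: the action either has Popa's relative Property~T, or is weakly compact.
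\end{abstract}

\section{Introduction}

Let $\Gamma$ be a countable group acting on a non-atomic standard probability space $(X,\mu)$ and preserving $\mu$. A {\it coupling} is a probability measure on $X\times X$ with both marginals equal to $\mu$. We let $\Gamma$ act diagonally on $X\times X$, write $\|\cdot\|$ for the total variation norm, and consider the following conditions on a sequence $(\nu_n)$ of couplings:
\begin{itemize}
\item[(P1)] $\nu_n(A\times(X-A))\to 0$ for every Borel subset $A$ of $X$;
\item[(P2)] $\nu_n$ vanishes on the diagonal;
\item[(P3)] $\|\gamma\nu_n-\nu_n\|\to 0$ for every $\gamma\in\Gamma$.
\end{itemize}
The action is {\it rigid} if no sequence satisfies all three. For free ergodic actions, Ioana \cite[Theorem~0.3]{Ioa} proved that this is Popa's relative Property~T for the inclusion $L^\infty(X)\subset L^\infty(X)\rtimes\Gamma$ \cite{Pop}. At the other extreme, the action is {\it weakly compact} \cite[Definition~3.1]{OP} if some sequence satisfying (P1) and (P3) consists of measures having a density with respect to $\mu\otimes\mu$.

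These notions are well understood for algebraic actions. If $X$ is the dual of a discrete abelian group $A$ on which $\Gamma$ acts by automorphisms, rigidity amounts to relative Property~T for $(\Gamma\ltimes A,A)$. Cornulier and Tessera \cite{CT}, and independently Ioana \cite{Ioa}, characterized its failure by the existence of almost invariant measures on $X$ concentrating near the identity, and it is observed in \cite{CT} that these cannot always be chosen with a density. For tori the question becomes one about invariant measures on a projective space, as in Burger's work \cite{Bur}. Ioana \cite{Ioa} used this to show that every ergodic subrelation of the action of $\SL_2(\Z)$ on $\T^2$ is rigid or hyperfinite. Affine actions on homogeneous spaces were studied by Ioana and Shalom \cite{IS} and by Bouljihad \cite{Bou}. In all these cases, the difference of two nearby points obeys a linear law.

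This paper deals with arbitrary smooth actions, where there is no such law. It costs nothing to work in a larger class. Let $X$ be a Borel subset of $\R^d$ of Lebesgue measure one, and $\mu$ the Lebesgue measure on $X$. A measure-preserving action on $X$ is {\it piecewise $C^r$} if, for every $\gamma$, almost all of $X$ is covered by countably many Borel sets, on each of which $\gamma$ agrees with a $C^r$ map $\R^d\to\R^d$. Using volume-preserving charts, every $C^r$ action on a manifold preserving a smooth volume of total mass one is of this form. So is every action whose orbits are contained in those of a piecewise $C^r$ action; our results therefore apply to all subrelations. The derivative $D(\gamma,x)$ is defined almost everywhere. Through it, $\Gamma$ acts on $X\times\PP$ and $X\times\FF$, where $\PP$ is the space of lines and $\FF$ the space of complete flags of $\R^d$.

\begin{thm}\label{mainintro}
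For a piecewise $C^\infty$ action, in any dimension, the following are equivalent.
\begin{itemize}
\item[(W)] The action is weakly compact.
\item[(F)] Some $\Gamma$-invariant probability measure on $X\times\FF$ projects to $\mu$.
\end{itemize}
The implication (F)$\Rightarrow$(W) holds for piecewise $C^1$ actions.
\end{thm}

For ergodic actions, (F) means that the algebraic hull of the derivative cocycle is amenable (see \cite{Zim1}; we do not use this). Note that (F) refers to the differentiable structure, while (W) does not.

Write $\Lambda(\Gamma)$ and $\Lambda(M)$ for the Cowling--Haagerup constants of a group and of a von Neumann algebra; {\it weakly amenable} means that the constant is finite \cite[Chapter~12]{BO}. Ozawa \cite{Oza} determined when a semidirect product with amenable kernel can be weakly amenable, in terms of an invariant mean on the kernel. Here is the nonlinear counterpart.

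\begin{cor}\label{cowa}
For a piecewise $C^\infty$ action, $M=L^\infty(X)\rtimes\Gamma$ is weakly amenable if and only if $\Gamma$ is weakly amenable and (F) holds. In this case $\Lambda(M)=\Lambda(\Gamma)$.
\end{cor}

\begin{cor}\label{cooe}
If two piecewise $C^\infty$ actions, possibly of different groups and in different dimensions, are orbit equivalent, and one satisfies (F), then so does the other.
\end{cor}

We now turn to relative Property~T. Consider the following weakening of (F).
\begin{itemize}
\item[(L)] Some $\Gamma$-invariant probability measure on $X\times\PP$ projects to $\mu$.
\end{itemize}

\begin{thm}\label{rigid}
\begin{enumerate}
\item A piecewise $C^1$ action which fails (L) is rigid.
\item Consider a piecewise $C^1$ action with $d=2$, or with $d=4$ and preserving a measurable field of complex structures. If (L) holds, it is weakly compact and not rigid. Otherwise, it is rigid and not weakly compact.
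\item For $d=3$, there is an ergodic piecewise $C^\infty$ action which is rigid and satisfies (L).
\end{enumerate}
\end{thm}

Part (2) covers area-preserving actions on real surfaces and volume-preserving holomorphic actions on complex surfaces, with no assumption on the group. Part (3) shows that, in our class, it does not extend to higher dimension.

\begin{cor}\label{cosurf}
In the situation of Theorem \ref{rigid}(2), assume that the action is free and ergodic, and that $\Gamma$ is weakly amenable and has the Haagerup Property (for instance, $\Gamma$ is free). If (L) holds, the factor $M=L^\infty(X)\rtimes\Gamma$ is weakly amenable and has the Haagerup Property. Otherwise, $L^\infty(X)\subset M$ has relative Property~T and $M$ has neither property.
\end{cor}

The main point of the paper is (W)$\Rightarrow$(F). Rescaling the couplings around the diagonal only gives (L); this is Ioana's argument for $\T^2$, and it yields Theorem \ref{rigid}(1). It cannot reach the rest of the flag, because a coupling with a density can live in a tube around a curve, far thinner than the error made by linearizing. Instead, we turn the coupling into a stationary random walk on pairs of points which never separate. Yomdin's method \cite{Yom}, in an integrated form close to Kozlovski's \cite{Koz}, forces the derivative to grow slowly along this walk. An entropy argument, in the spirit of Kaimanovich--Vershik \cite{KV} and Ledrappier \cite{Led}, then produces almost invariant measures on frames. The converse implication develops Zimmer's construction of almost invariant kernels from an invariant measurable metric \cite{Zim2}.

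Section \ref{equi} fixes notation and states Theorem \ref{main}, a longer form of Theorem \ref{mainintro}. The proofs are in Section \ref{proofs}.

\section{Equivalent formulations of weak compactness for smooth actions}\label{equi}

Set $G=\{g\in\GL_d(\R):|\det g|=1\}$, with a left Haar measure $dg$, and let $B$ be its upper triangular subgroup. Then $\FF=G/B$, and $B$ is solvable, hence amenable. Matrices carry the operator norm, so $\|g\|\ge1$ on $G$.

Fix a piecewise $C^1$ action. Two $C^1$ maps which agree on a Borel set have the same derivative at its density points. So $D(\gamma,x)$ is well defined almost everywhere and satisfies the chain rule. Since $\gamma$ is injective and preserves $\mu$, the area formula gives $D(\gamma,x)\in G$. By a {\it piece} of $\gamma$ we mean a Borel set on which $\gamma=f$ and $D(\gamma,\cdot)=Df$, for one map $f$ of the prescribed regularity.

For every $G$-space $Z$, the group $\Gamma$ acts on $X\times Z$ by
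$$\gamma(x,z)=(\gamma x,D(\gamma,x)z).$$
It preserves $d\mu\,dg$ on $X\times G$ and $d\mu\,dv$ on $X\times\R^d$. We denote by $\M(Z)$ the set of probability measures on $X\times Z$ which project to $\mu$. A subset of $\M(Z)$ {\it contains almost invariant measures} if, for every finite $S\subset\Gamma$ and every $\eps>0$, it contains some $m$ with $\|sm-m\|\le\eps$ for all $s\in S$.

For couplings, (P1) is equivalent to the condition that $|x-y|\to0$ in $\nu_n$-probability. In one direction, cover most of $X$ by finitely many sets of small diameter. In the other, approximate $1_A$ in $L^1(\mu)$ by a bounded uniformly continuous function. Under (P1), given a countable Borel partition of $X$, the points $x$ and $y$ lie in the same part with probability tending to one.

\begin{thm}\label{main}
For a piecewise $C^\infty$ action, the following are equivalent.
\begin{itemize}
\item[(W)] The action is weakly compact.
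\item[(F)] $\M(\FF)$ contains an invariant measure.
\item[(FR)] $\M(G)$ contains almost invariant measures.
\item[(D)] The set of elements of $\M(\R^d)$ having a density with respect to $d\mu\,dv$ contains almost invariant measures.
\end{itemize}
For piecewise $C^1$ actions, (F)$\Leftrightarrow$(FR)$\Rightarrow$(D)$\Rightarrow$(W).
\end{thm}

\begin{rem}
On a closed manifold, (F) and (L) pass to $C^1$ limits of volume-preserving actions, since the flag and projective bundles are compact. So rigidity is a $C^1$-open property of area-preserving actions on a closed surface. Likewise, by Corollary \ref{cowa}, weak amenability of the crossed product is a $C^1$-closed property of volume-preserving $C^\infty$ actions of a given group.
\end{rem}

\begin{rem}
Three questions remain open here, all for $d\ge3$. We do not know whether (W)$\Rightarrow$(F) holds in class $C^1$, nor whether the Haagerup Property of the crossed product implies (F). The example in Theorem \ref{rigid}(3) is only piecewise smooth, and we do not know whether an ergodic action by diffeomorphisms of a closed manifold can be rigid and satisfy (L).
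\end{rem}

\section{Proof of the results}\label{proofs}

We begin with three lemmas, then prove Theorems \ref{main} and \ref{rigid}, and finally the corollaries. For $Z=\PP$ or $\FF$, a {\it test function} is a bounded Borel function on $X\times Z$ which is continuous in the second variable.

\begin{lem}\label{compact}
Let $Z=\PP$ or $\FF$. Suppose that $m_n\in\M(Z)$ and $m_n(\phi\circ\gamma)-m_n(\phi)\to0$ for every $\gamma\in\Gamma$ and every test function $\phi$. Then $\M(Z)$ contains an invariant measure.
\end{lem}
\begin{proof}
The set $\M(Z)$ is a weak-star closed subset of the unit ball of $L^1(X,C(Z))^*$. Since $\phi\circ\gamma$ is again a test function, every accumulation point of $(m_n)$ is invariant.
\end{proof}

For $k\in L^1(X\times\R^d)$ and $t>0$, define a function on $X\times X$ by
$$k_t(x,y)=t^{-d}k\left(x,\frac{y-x}{t}\right).$$
Note that $\|k_t\|_1\le\|k\|_1$.

\begin{lem}\label{rescale}
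For a piecewise $C^1$ action, the following hold as $t\to0$.
\begin{itemize}
\item[(a)] Both marginal densities of $k_t$ tend in $L^1(X)$ to $x\mapsto\int k(x,v)\,dv$.
\item[(b)] $\|k_t\circ\gamma-(k\circ\gamma)_t\|_1\to0$ for every $\gamma\in\Gamma$.
\end{itemize}
\end{lem}
\begin{proof}
Both statements are linear in $k$ and pass to $L^1$ limits. For (a), we can thus take $k(x,v)=1_A(x)\phi(v)$ with $\phi\in C_c(\R^d)$. The marginal densities are
$$1_A(x)\int 1_X(x+tv)\phi(v)\,dv\quad\text{and}\quad 1_X(y)\int 1_A(y-tv)\phi(v)\,dv.$$
They tend to $1_A\int\phi$, by continuity of translations in $L^1$.

For (b), we can take $k(x,v)=1_{\gamma A}(x)\phi(v)$, where $\phi\ge0$ is in $C_c(\R^d)$ and $A$ is a piece on which $\gamma=f$. The substitution $y=x+tv$ embeds $L^1(X\times X)$ isometrically into $L^1(X\times\R^d)$. Set
$$b(x,v)=(k\circ\gamma)(x,v)=1_A(x)\phi(Df(x)v).$$
Then $(k\circ\gamma)_t$ becomes $b(x,v)1_X(x+tv)$, which tends to $b$ in $L^1$. The function $k_t\circ\gamma$ becomes a function $a_t\ge0$ satisfying
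$$a_t(x,v)\ge 1_A(x)\,1_A(x+tv)\,\phi\left(\frac{f(x+tv)-f(x)}{t}\right).$$
The right-hand side tends to $b$ locally in measure, so $\int(b-a_t)_+\to0$ by dominated convergence. Since $\int a_t\le\int k=\int b$, we get $\|a_t-b\|_1\le2\int(b-a_t)_+\to0$.
\end{proof}

The next lemma is the only place where higher derivatives are needed. It is a variant of Yomdin's estimate for curves \cite{Yom}, and we include the proof.

\begin{lem}\label{yomdin}
Let $\mathcal F$ be a finite set of compactly supported $C^\infty$ maps $\R^d\to\R^d$, and $\eps>0$. There exist $\delta,C>0$ with the following property. Let $n\ge1$, $f_1,\dots,f_n\in\mathcal F$ and $x_0,\dots,x_n\in\R^d$. Set $w_0=\mathrm{id}$, $w_j=f_j\circ\dots\circ f_1$ and
$$W=\{y\in\R^d:\ |w_j(y)-x_j|\le\delta\text{ for }0\le j\le n\}.$$
Then
$$\int_W\|Dw_n(y)\|\,dy\le Ce^{\eps n}.$$
\end{lem}
\begin{proof}
Fix an integer $r\ge2$; the constants $c_1,c_2,c_3,c_4\ge1$ below depend only on $r$. Say that a curve defined on a compact interval is {\it normalized} if, after affine reparametrization by $[0,1]$, its derivatives of orders $1,\dots,r$ have norm at most one. A normalized curve has length at most one.

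We first claim that if $\sigma:[0,1]\to\R^d$ satisfies $|\sigma^{(r)}|\le A$ with $A\ge1$, then $\{|\sigma|\le1\}$ is covered by at most $c_2A^{1/r}$ intervals on which $\sigma$ is normalized. Cutting $[0,1]$ into $\lceil A^{1/r}\rceil$ equal parts and reparametrizing, we can suppose that $A=1$. Let $P$ be the Taylor polynomial of $\sigma$ at $0$ of degree $r-1$. The derivatives of $\sigma-P$ of orders $0,\dots,r$ are bounded by one. So $\{|\sigma|\le1\}$ is contained in $\{|P|^2\le4\}$, which is a union of at most $2r$ intervals. Reparametrize one of them by $[0,1]$. Then $P$ becomes a polynomial of degree less than $r$ bounded by $2$ on $[0,1]$, so its derivatives are bounded in terms of $r$. Hence those of $\sigma$, up to order $r$, are bounded by some integer $c_1$. Cutting again into $c_1$ equal parts proves the claim.

Let $L\ge1$ bound $\|Df\|$ for $f\in\mathcal F$, and fix an integer $N\ge1$. If $f$ is a composition of at most $N$ elements of $\mathcal F$ and $a,b\in\R^d$, set
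$$\tilde f(z)=\frac{f(a+\delta z)-b}{\delta}.$$
Then $\|D\tilde f\|\le L^N$, and $\|D^k\tilde f\|=O(\delta^{k-1})$ uniformly in $f,a,b$. Choose $\delta$ so small that $\|D^k\tilde f\|\le1$ for $2\le k\le r$. By the chain rule, every normalized curve $\sigma$ on $[0,1]$ satisfies $|(\tilde f\circ\sigma)^{(r)}|\le c_3L^N$. By the claim, $\{|\tilde f\circ\sigma|\le1\}$ is covered by at most $c_4L^{N/r}$ intervals on which $\tilde f\circ\sigma$ is normalized.

Let $\sigma(t)=z+te_i$, $t\in[0,1]$, be a segment parallel to the $i$-th axis, and put $y(t)=x_0+\delta\sigma(t)$. Split $f_1,\dots,f_n$ into $q=\lceil n/N\rceil$ blocks of length at most $N$. Apply the previous paragraph to each block in turn, with $a$ and $b$ the points $x_j$ at its two ends. We find that $\{t:y(t)\in W\}$ is covered by at most $(c_4L^{N/r})^q$ intervals on which the curve $t\mapsto(w_n(y(t))-x_n)/\delta$ is normalized. The velocity of this curve is $\partial_iw_n(y(t))$. Therefore
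$$\int_{\{t:\,y(t)\in W\}}|\partial_iw_n(y(t))|\,dt\le(c_4L^{N/r})^q.$$
The set $W$ lies in the cube $x_0+[-\delta,\delta]^d$. Integrating over parallel segments and summing over $i$, we obtain
$$\int_W\|Dw_n(y)\|\,dy\le d\,(2\delta)^d\,(c_4L^{N/r})^q.$$
Now choose $r$ with $L^{1/r}\le e^{\eps/2}$, then $N$ with $c_4\le e^{\eps N/2}$, and then $\delta$ as above. We get $(c_4L^{N/r})^q\le e^{\eps N}e^{\eps n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We establish
$$\text{(F)}\Leftrightarrow\text{(FR)}\Rightarrow\text{(D)}\Rightarrow\text{(W)}\Rightarrow\text{(FR)}.$$
Only the last implication requires more than $C^1$ regularity. Throughout, $S$ is a finite symmetric subset of $\Gamma$ containing $1$.

\medskip
\noindent$\bullet$ (FR)$\Rightarrow$(F). Push the measures forward by the equivariant map $X\times G\to X\times G/B$ and apply Lemma \ref{compact}.

\medskip
\noindent$\bullet$ (F)$\Rightarrow$(FR). Let $m\in\M(\FF)$ be invariant and $\eps>0$. Choose a Borel section $\sigma:G/B\to G$, and define $\beta(\gamma,x,z)\in B$ by
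$$D(\gamma,x)\,\sigma(z)=\sigma(D(\gamma,x)z)\,\beta(\gamma,x,z).$$
There is a compact set $K\subset B$ such that $m\{\beta(s,\cdot,\cdot)\notin K\}\le\eps$ for all $s\in S$. As $B$ is amenable, it carries a probability measure $\rho$ with $\|b\rho-\rho\|\le\eps$ for all $b\in K$. Let $\tilde m\in\M(G)$ be the image of $m\otimes\rho$ under $(x,z,b)\mapsto(x,\sigma(z)b)$. By invariance of $m$,
$$\|s\tilde m-\tilde m\|\le\int\|\beta(s,x,z)\rho-\rho\|\,dm(x,z)\le3\eps\qquad(s\in S).$$

\medskip
\noindent$\bullet$ (FR)$\Rightarrow$(D). Given $m\in\M(G)$, let $m'$ be the law of $(x,gv)$, where $(x,g)$ has law $m$ and $v$ is independent and uniform in the unit ball. Then $m'\in\M(\R^d)$ has a density, and $\|sm'-m'\|\le\|sm-m\|$.

\medskip
\noindent$\bullet$ (D)$\Rightarrow$(W). Let $k\ge0$ satisfy $\int k(x,v)\,dv=1$ for almost every $x$, and $\|k\circ s-k\|_1\le\eps$ for $s\in S$. By Lemma \ref{rescale}(b), $\|k_t\circ s-k_t\|_1\le2\eps$ for small $t$. The mass of $k_t$ on $\{|x-y|>\eps\}$ tends to zero with $t$.

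It remains to correct the marginals. The first marginal density of $k_t$ is at most one. Call the second one $h_t$; it tends to $1$ in $L^1$ by Lemma \ref{rescale}(a). The function $p(x,y)=k_t(x,y)/\max(1,h_t(y))$ has marginal densities $p_1,p_2\le1$ and total mass $1-\theta$, where $\theta=\int(1-h_t)_+$. Then
$$p(x,y)+\theta^{-1}(1-p_1(x))(1-p_2(y))$$
is the density of a coupling (omit the second term if $\theta=0$), at distance at most $\|h_t-1\|_1$ from $k_t$. Letting $S$ exhaust $\Gamma$ and $\eps$ tend to zero, with $t$ small enough each time, we obtain couplings with densities satisfying (P1) and (P3).

\medskip
\noindent$\bullet$ (W)$\Rightarrow$(FR). Let $(\nu_n)$ witness (W), and fix $0<\eta<1/4$. Denote by $u$ the uniform probability on $S$, and by $\KL(\alpha\,|\,\alpha')=\int\log(d\alpha/d\alpha')\,d\alpha$ the relative entropy.

\smallskip
{\it Step 1: choice of a density.} For each $s\in S$, choose finitely many disjoint bounded pieces $A_{s,i}$ of $s$, of total measure at least $1-\eta/|S|$. After multiplying by cut-off functions, the corresponding maps $f_{s,i}$ are compactly supported. Apply Lemma \ref{yomdin} to this finite family, with $\eps=\eta$, to get $\delta$ and $C$.

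Let $U$ be the set of pairs $(x,y)$ such that $|x-y|\le\delta$ and, for every $s\in S$, the points $x$ and $y$ lie in a common $A_{s,i}$. By (P1), $\liminf\nu_n(U)\ge1-\eta$. Fix $n$ large. Restrict $\nu_n$ to a subset of $U$, of measure at least $1-2\eta$, on which its density is bounded, and normalize. We get a probability measure $\nu$ with $\|\nu-\nu_n\|\le4\eta$. Its density $p$ is bounded and vanishes outside $U$, its second marginal is within $4\eta$ of $\mu$, and
$$\|p\circ s-p\|_1\le9\eta\qquad(s\in S).$$
From now on, the letter $n$ denotes time.

\smallskip
{\it Step 2: a stationary walk which stays in $U$.} We use the Metropolis rule. For $z\in X\times X$ with $p(z)>0$, define a probability $q_z$ on $S$ by
$$q_z(s)=\frac1{|S|}\min\left(1,\frac{p(sz)}{p(z)}\right)\quad(s\ne1),$$
the remaining mass being put on $1$. Let $z_0$ have law $\nu$. Given the past, draw $s_j$ according to $q_{z_{j-1}}$ and set $z_j=s_jz_{j-1}$. Write $z_j=(x_j,y_j)$.

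We have $p(z)q_z(s)=p(sz)q_{sz}(s^{-1})$, and each $s$ preserves $\mu\otimes\mu$. Hence every $z_j$ has law $\nu$. Moreover $q_z(s)\le1/|S|$ for $s\ne1$, and $q_z(1)\ge1/|S|$, so
$$\KL(q_z\,|\,u)\le\log(|S|q_z(1))\le|S|q_z(1)-1=\sum_{s\ne1}\left(1-\frac{p(sz)}{p(z)}\right)_+.$$
Since $\int(p-p\circ s)_+=\frac12\|p\circ s-p\|_1$, integration gives
\begin{equation}\label{cost}
\int\KL(q_z\,|\,u)\,d\nu(z)\le\kappa,\qquad\text{where }\kappa=5|S|\eta.
\end{equation}

\smallskip
{\it Step 3: the derivative grows slowly.} Put $D_n=D(s_n\cdots s_1,y_0)$. With respect to $P=\mu\otimes\mu\otimes u^{\otimes n}$, the law of $(x_0,y_0,s_1,\dots,s_n)$ has density
$$\Phi=p(z_0)\prod_{j=1}^n|S|\,q_{z_{j-1}}(s_j).$$
By (\ref{cost}) and stationarity, $\E\log\Phi\le\log\|p\|_\infty+n\kappa$. Jensen's inequality gives
$$\E\log\|D_n\|-\E\log\Phi\le\log\E\frac{\|D_n\|}{\Phi}=\log\int_{\{\Phi>0\}}\|D_n\|\,dP.$$

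Fix $x_0,s_1,\dots,s_n$; this determines $x_1,\dots,x_n$. If $\Phi>0$, then $p(z_j)>0$, and so $z_j\in U$, for all $j\le n$. Consequently $s_j$ acts on $y_{j-1}$ by the map $f_j=f_{s_j,i}$, where $i$ is determined by $x_{j-1}\in A_{s_j,i}$. These maps do not depend on $y_0$. In the notation of Lemma \ref{yomdin}, we thus have $y_0\in W$ and $D_n=Dw_n(y_0)$. The integral in $y_0$ is therefore at most $Ce^{\eta n}$, and so is the integral with respect to $P$. We conclude that
\begin{equation}\label{slow}
\E\log\|D_n\|\le(\kappa+\eta)n+O(1).
\end{equation}
Here and below, $O(1)$ is bounded independently of $n$.

\smallskip
{\it Step 4: entropy of frames.} Let $g_0$ be independent of the walk, and uniform for the Haar measure on $\{g\in G:\|g\|\le2\}$. Set $F_0=(y_0,g_0)$ and $F_j=s_jF_{j-1}=(y_j,D_jg_0)$. Let $m_j$ be the law of $F_j$, and $\lambda=d\mu\,dg$.

Since $\Gamma$ preserves $\lambda$ and $m_j\le\sum_{s\in S}sm_{j-1}$, each $m_j$ has a bounded density $\psi_j$ with respect to $\lambda$. Also $\|D_j\|$ is bounded for each $j$, so $m_j$ is carried by a set of finite $\lambda$-measure. Thus the entropy $h_j=-\int\psi_j\log\psi_j\,d\lambda$ is finite.

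The Haar measure of a subset of $G$ is proportional to the Lebesgue measure of the union of the segments joining it to $0$ in the space of matrices. Hence $\{\|g\|\le T\}$ has measure $O(T^{d^2})$, and $\int_G\|g\|^{-K}dg$ is finite for $K=d^2+1$. By Jensen's inequality and (\ref{slow}),
\begin{equation}\label{entropy}
h_n\le K\,\E\log\|D_ng_0\|+\log\int_G\|g\|^{-K}dg\le K(\kappa+\eta)n+O(1).
\end{equation}

Let $\pi_j^-$ and $\pi_j^+$ be the laws of $(s_j,F_{j-1})$ and $(s_j,F_j)$, and set
$$a_j=\KL(\pi_j^-\,|\,u\otimes m_{j-1}),\qquad b_j=\KL(\pi_j^+\,|\,u\otimes m_j).$$
The bijection $(s,F)\mapsto(s,sF)$ preserves $u\otimes\lambda$ and maps $\pi_j^-$ to $\pi_j^+$. So these two laws have the same finite entropy $H_j$ with respect to $u\otimes\lambda$. We have $a_j=h_{j-1}-H_j$ and $b_j=h_j-H_j$, whence
$$b_j=a_j+h_j-h_{j-1}.$$
Given $(z_0,g_0,s_1,\dots,s_{j-1})$, which determines $F_{j-1}$, the law of $s_j$ is $q_{z_{j-1}}$. By convexity of relative entropy and (\ref{cost}), $a_j\le\kappa$. Summing over $j$ and using (\ref{entropy}), we get
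$$\sum_{j=1}^nb_j\le\big(\kappa+K(\kappa+\eta)\big)n+O(1).$$
Hence for some $j$, both $a_j$ and $b_j$ are at most $\kappa'=(K+1)(\kappa+\eta)$.

By Pinsker's inequality, $\|\pi_j^--u\otimes m_{j-1}\|$ and $\|\pi_j^+-u\otimes m_j\|$ are at most $\sqrt{2\kappa'}$. Transporting the first estimate by $(s,F)\mapsto(s,sF)$ and comparing with the second, we obtain
$$\frac1{|S|}\sum_{s\in S}\|sm_{j-1}-m_j\|\le2\sqrt{2\kappa'}.$$
As $1\in S$, it follows that $\|sm_{j-1}-m_{j-1}\|\le2|S|\sqrt{2\kappa'}$ for all $s\in S$.

Finally, the projection of $m_{j-1}$ to $X$ is the second marginal of $\nu$. Replace it by $\mu$ while keeping the conditional measures (chosen arbitrarily where they are undefined). This moves $m_{j-1}$ by at most $4\eta$, and gives $m\in\M(G)$ with
$$\|sm-m\|\le2|S|\sqrt{2\kappa'}+8\eta\qquad(s\in S).$$
For fixed $S$, the right-hand side tends to zero with $\eta$.
\end{proof}

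\begin{proof}[Proof of Theorem \ref{rigid}]
(1) Suppose that $(\nu_n)$ satisfies (P1), (P2) and (P3). By (P2), we can define $m_n\in\M(\PP)$ as the image of $\nu_n$ under $(x,y)\mapsto(x,[y-x])$. Let $\phi$ be a test function and $\gamma\in\Gamma$. By (P3),
$$m_n(\phi\circ\gamma)-m_n(\phi)=\int\Big(\phi\big(\gamma x,D(\gamma,x)[y-x]\big)-\phi\big(\gamma x,[\gamma y-\gamma x]\big)\Big)d\nu_n+o(1).$$
Choose finitely many disjoint compact pieces of $\gamma$, of total measure at least $1-\eta$. On these, $D(\gamma,x)^{-1}$ is bounded. So for $x\neq y$ in a common piece, the distance in $\PP$ between $D(\gamma,x)[y-x]$ and $[\gamma y-\gamma x]$ tends to zero uniformly as $|x-y|\to0$. Since $\eta$ is arbitrary, (P1) shows that this distance tends to zero in $\nu_n$-probability. The modulus of continuity of $\phi(\gamma x,\cdot)$ is bounded and tends to zero for every $x$, and $x$ has the fixed law $\mu$. Hence the integral tends to zero, and Lemma \ref{compact} gives (L).

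(2) We first check that (L) implies (F). For $d=2$ there is nothing to prove, as $\FF=\PP$. In the complex case, a real line at $x$ spans a complex line $V$. The spaces $V$ and $\R^4/V$ are one-dimensional over $\mathbf C$, so their sets of real lines carry canonical rotation-invariant probabilities. Choosing a real line in each, independently, defines a random complete flag through $V$. This construction is equivariant, so it turns an invariant element of $\M(\PP)$ into an invariant element of $\M(\FF)$.

Thus (L) implies (W), by Theorem \ref{main}. A measure with a density vanishes on the diagonal, so (W) implies that the action is not rigid. By (1), this in turn implies (L).

(3) Let $K\subset[0,2]$ be a compact set of measure one with empty interior. Let $c$ be a primitive of a non-negative $C^\infty$ function whose zero set is exactly $K$. Then $c$ is injective, and $c'=0$ on $K$. Let $\rho$ be the first return map to $K$ of an ergodic rotation of $\R/3\Z$; it is an ergodic piecewise translation.

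Identify $\T^2$ with $[0,1)^2$ and set $X=\T^2\times K$. Let $\Gamma$ be generated by $\SL_2(\Z)$ acting on the first factor, by $\rho$ acting on the second, and by
$$\tau(x,t)=\big(x+(c(t),0),t\big).$$
This action is piecewise $C^\infty$. It is ergodic, because $\SL_2(\Z)\times\langle\rho\rangle$ already acts ergodically. The derivative of every generator fixes the third basis vector, so (L) holds.

Suppose that $(\nu_n)$ satisfies (P1), (P2) and (P3). To a pair of distinct points $(x,t)$ and $(x',t')$, attach $(v,e)\in\R^2\times\R$, where $v\in(-\frac12,\frac12]^2$ represents $x'-x$ and $e=c(t')-c(t)$. This vector is non-zero, as $c$ is injective, and it tends to zero in $\nu_n$-probability. When it is small enough, a given $g\in\SL_2(\Z)$ changes it into $(gv,e)$, and $\tau$ changes it into $(v+(e,0),e)$. So any accumulation point of the laws of the line $[v:e]$ is a probability measure on the projective plane, invariant under these linear maps.

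On the affine chart $\{e\ne0\}$, the map $\tau$ is a non-trivial translation, so this chart has measure zero. We are left with an $\SL_2(\Z)$-invariant probability on the projective line $\{e=0\}$, and no such measure exists. Hence the action is rigid.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cowa}]
We use that $\Lambda(L\Gamma)=\Lambda(\Gamma)$ \cite[Theorem~12.3.10]{BO}. There is a normal conditional expectation from $M$ onto $L\Gamma$, so $\Lambda(\Gamma)\le\Lambda(M)$. Ozawa \cite[Theorem~B]{Oza} proved that in a weakly amenable finite von Neumann algebra, the normalizer of any amenable subalgebra acts on it weakly compactly. So if $M$ is weakly amenable, then (W) holds, and (F) follows from Theorem \ref{mainintro}.

Conversely, (F) implies (W), and it remains to show that (W) implies $\Lambda(M)\le\Lambda(\Gamma)$. This is an instance of a permanence result of Anantharaman-Delaroche \cite{AD}; here is a direct argument. Let $p_n$ be the densities given by (W). Replacing $p_n$ by a conditional expectation close to it in $L^1$, we can suppose that it is constant on the products of atoms of a finite partition of $X$. Let $(e_i)_{i\le k}$ be a real orthonormal basis of the functions constant on these atoms, and write
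$$\xi_n(x,y)=\sqrt{p_n(x,y)}=\sum_ia_i(x)e_i(y).$$

View $M$ inside $\mathcal B(L^2(X))\,\bar\otimes\,L\Gamma$ in the standard way, and let $\alpha_n:M\to M_k(L\Gamma)$ be the compression to the span of the $e_i$. Define $\beta_n:M_k(L\Gamma)\to M$ by $\beta_n((z_{ij}))=\sum a_iz_{ij}a_j$. Since $\sum a_i(x)^2=\int p_n(x,y)\,d\mu(y)=1$, both maps are normal, unital and completely positive.

For $f\in L^\infty(X)$ and the canonical unitary $u_\gamma$, we find $\beta_n\alpha_n(fu_\gamma)=f_nu_\gamma$, where
$$f_n(x)=\int\xi_n(x,y)\,f(y)\,\xi_n(\gamma^{-1}x,\gamma^{-1}y)\,d\mu(y).$$
In particular $\beta_n\alpha_n$ preserves the trace. Moreover $\|f_n\|_\infty\le\|f\|_\infty$, and
$$\|f_n-f\|_1\le\|f\|_\infty\|p_n\circ\gamma^{-1}-p_n\|_1^{1/2}+\int|f(x)-f(y)|\,p_n\,d(\mu\otimes\mu).$$
This tends to zero, by (P3) and (P1). Therefore $\beta_n\alpha_n$ tends to the identity of $M$, pointwise for the norm of $L^2(M)$. If $(\theta_i)$ is a net of normal finite rank maps approximating the identity of $L\Gamma$, then the maps $\beta_n(\mathrm{id}\otimes\theta_i)\alpha_n$ are normal, have finite rank and approximate the identity of $M$. Their completely bounded norms are at most those of the $\theta_i$.
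\end{proof}

\begin{proof}[Proof of Corollary \ref{cooe}]
By Theorem \ref{mainintro}, it suffices to recall why (W) only depends on the orbits \cite{OP}. Let $(\nu_n)$ witness (W), and let $\theta$ be an automorphism of $(X,\mu)$ equal to $\gamma_j\in\Gamma$ on $A_j$, for some countable partition $(A_j)$. Put $B_j=\gamma_jA_j$. The image under $\theta$ of the restriction of $\nu_n$ to $A_j\times A_j$ is the restriction of $\gamma_j\nu_n$ to $B_j\times B_j$. By (P1) and (P3), for every $J$,
$$\limsup_n\|\theta\nu_n-\nu_n\|\le2\sum_{j>J}\mu(A_j).$$
So $(\nu_n)$ also witnesses (W) for any other action with the same orbits.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cosurf}]
If (L) holds, then so does (W), by Theorem \ref{rigid}(2). The proof of Corollary \ref{cowa} then shows that $M$ is weakly amenable. In that proof, take for $\theta_i$ the multiplier by a normalized positive definite function $\phi_i\in c_0(\Gamma)$, with $\phi_i\to1$. The map $\beta_n(\mathrm{id}\otimes\theta_i)\alpha_n$ is unital, completely positive and trace-preserving. On each summand $L^2(X)u_\gamma$ of $L^2(M)$, it acts as $\phi_i(\gamma)$ times a finite rank contraction. It is thus compact on $L^2(M)$, and $M$ has the Haagerup Property.

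If (L) fails, the action is rigid and not weakly compact. By Ozawa's theorem quoted above, $M$ is not weakly amenable. By \cite[Theorem~0.3]{Ioa}, the inclusion $L^\infty(X)\subset M$ has relative Property~T. So every trace-preserving unital completely positive map close enough to the identity is uniformly close to it, in $L^2(M)$, on the unit ball of $L^\infty(X)$ \cite[Section~4]{Pop}. This ball contains unitaries tending weakly to zero, so no such map is compact. Hence $M$ does not have the Haagerup Property.
\end{proof}

\end{document}
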